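\documentclass[12pt]{amsart}
\usepackage{amssymb,amsthm}
\usepackage{a4wide}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\mass}{\operatorname{mass}}
\newcommand{\Fill}{\operatorname{Fill}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\HH}{\operatorname{H}}
\newcommand{\Image}{\operatorname{Im}}
\newcommand{\Ker}{\operatorname{Ker}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\vol}{\operatorname{vol}}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}

\begin{document}

\title[Cheeger's question and Poincar\'e inequalities for forms]
{Cheeger's question and $L^q$ Poincar\'e inequalities for differential
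forms on finite covers}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We determine the possible growth exponents of the $L^q$ Poincar\'e constants
for $p$-forms, $1 \le p \le n-2$, along finite covers of a closed
$n$-manifold, for all $p$ and $q$ at once. The only constraints come from
H\"older's inequality and Poincar\'e duality. All possibilities occur for one
base manifold, which is hyperbolic when $n=3$. In particular, the inequalities
of Cheeger and Buser both fail in these degrees under bounded geometry. We
also show that any closed set compatible with duality is the set of exponents
at which a uniform Poincar\'e inequality fails.
\end{abstract}

\maketitle

\section{Introduction} \label{sec1}

Let $M$ be a closed connected oriented Riemannian $n$-manifold. The first
positive eigenvalue $\lambda_0$ of its Laplacian on functions is tied to its
isoperimetric constant $h$ by two classical inequalities.

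\begin{theorem} (Cheeger \cite{Cheeger}, Buser \cite{Buser}) \label{thmCB}
One has $\lambda_0 \ge h^2/4$. If $\Ric_M \ge -(n-1)$ then also
$\lambda_0 \le C(n)(h + h^2)$.
\end{theorem}

Cheeger asked for a version of his inequality for differential forms, and the
question reappears as Problem 79 in Yau's list \cite{Yau}. For
$0 \le p \le n-1$, let $\lambda_p$ be the lowest eigenvalue of the Hodge
Laplacian on coexact $p$-forms. The counterpart of $h$ is
\begin{equation} \label{defh}
h_p(M) = \inf_T \frac{\mass(\partial T)}
{\inf \{\mass(T') : \partial T' = \partial T\}},
\end{equation}
where $T$ and $T'$ are real normal $(p+1)$-currents, $\partial T \neq 0$, and
mass is the norm dual to the supremum norm on forms. As $h_{n-1} = h$ and
$\lambda_{n-1} = \lambda_0$, the question concerns the degrees
$1 \le p \le n-2$.

Most earlier work is for $p=1$. Lipnowski and Stern \cite{Lipnowski-Stern}
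and Rudd \cite{Rudd1} compared $\lambda_1$ with a stable isoperimetric ratio
on hyperbolic manifolds, up to factors that grow with the volume. Boulanger
and Courtois \cite{Boulanger-Courtois} proved that
$\lambda_1 \ge \min(1, c\,h_1)^2$, where $c$ depends on curvature and diameter
bounds. They also gave cusp-like metrics on $S^3$ to show that the diameter
must enter. Refining this and an estimate of Zung \cite{Zung}, Rudd
\cite{Rudd2} proved an inequality that reads
$\lambda_1 \ge c\, h_1^2/\vol(M)$ under bounded geometry. These results leave
open whether, in the absence of any local degeneration, a lower bound on one
of $h_p$ and $\lambda_p$ gives a lower bound on the other.

We answer this as part of a more general problem. For $1 \le q \le \infty$,
define the Poincar\'e constant
\begin{equation} \label{defP}
P_{p,q}(M) = \sup_{\alpha} \inf_{\beta}
\frac{\|\alpha + \beta\|_{L^q}}{\|d\alpha\|_{L^q}},
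\end{equation}
where $\alpha$ runs over the smooth $p$-forms with $d\alpha \neq 0$ and
$\beta$ over the smooth closed $p$-forms. Then
\begin{equation} \label{ends}
\lambda_p = P_{p,2}^{-2}, \qquad h_p = P_{p,\infty}^{-1}.
\end{equation}
The first identity is the variational principle of Cheeger and Dodziuk
\cite{Dodziuk}; see also \cite[Section 1]{Lott}. The second is Lemma
\ref{lemh} below. Thus Cheeger's question is a case of the following one.
What relations hold among the numbers $P_{p,q}$? We consider finite covers of
a fixed manifold, so that all of the local geometry is fixed.

Call a tuple $(\phi_1, \ldots, \phi_{n-2})$ of functions
$[0,1] \to [0,\infty)$ \emph{admissible} if
\begin{equation} \label{adm}
|\phi_p(x) - \phi_p(y)| \le |x-y| \quad \mbox{and} \quad
\phi_{n-1-p}(x) = \phi_p(1-x)
\end{equation}
for all $p$, $x$ and $y$. We write $\supp(\phi_p)$ for the closure of
$\{\phi_p > 0\}$.

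\begin{theorem} \label{thmmain}
For each $n \ge 3$ there is a closed connected oriented Riemannian
$n$-manifold $M$, hyperbolic if $n=3$, for which the following conditions on
a tuple of real-valued functions $(\phi_1, \ldots, \phi_{n-2})$ on $[0,1]$
are equivalent.
\begin{enumerate}
\item The tuple is admissible.
\item There are connected finite covers $M_N \to M$ with
$\vol(M_N) \to \infty$ and
\[
\lim_{N \to \infty} \frac{\log P_{p,q}(M_N)}{\log \vol(M_N)} = \phi_p(1/q)
\qquad (1 \le p \le n-2, \ 1 \le q \le \infty).
\]
\end{enumerate}
The covers can be chosen so that $h(M_N)$ is bounded away from zero, and so
that $P_{p,q}(M_N)$ is bounded whenever $1/q \notin \supp(\phi_p)$.
\end{theorem}

The implication from (2) to (1) holds for every base manifold and is easy.
The content is that there are no further constraints. In particular, neither
half of Theorem \ref{thmCB} extends to the constants $h_p$.

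\begin{corollary} \label{corCB}
Let $M$ be as in Theorem \ref{thmmain} and let $0 < \epsilon < \frac12$. For
each of the following statements, there are $c>0$ and a sequence of connected
finite covers $M_N$ with $\vol(M_N) \to \infty$ for which it holds.
\begin{enumerate}
\item $h_p(M_N) \ge c$ for $1 \le p \le n-1$, while
$\lambda_p(M_N) \le \vol(M_N)^{-1+\epsilon}$ for $1 \le p \le n-2$.
\item $\lambda_p(M_N) \ge c$ for $0 \le p \le n-1$, while
$h_p(M_N) \le \vol(M_N)^{-\frac12+\epsilon}$ for $1 \le p \le n-2$.
\end{enumerate}
\end{corollary}

For functions, a uniform $L^q$ Poincar\'e inequality along a sequence of
covers holds either for all finite $q$ or for none; compare
\cite{Matousek}. The next result shows how far this is from being true for
forms.

\begin{theorem} \label{thmclosed}
Let $M$ be as in Theorem \ref{thmmain}. Let $E_1, \ldots, E_{n-2}$ be closed
subsets of $[0,1]$ with $E_{n-1-p} = 1 - E_p$. Then there are connected finite
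covers $M_j \to M$ such that $P_{p,q}(M_j)$ tends to infinity if
$1/q \in E_p$, and is bounded if $1/q \notin E_p$.
\end{theorem}

For example, one can have $\lambda_p(M_j) \to 0$ while the $L^q$ Poincar\'e
inequality for $p$-forms holds uniformly in $j$ for each $q \neq 2$, including
$q=1$ and $q=\infty$. This does not contradict the Riesz--Thorin theorem,
since the optimal primitives depend on $q$.

\begin{remark}
The constant used in \cite{Boulanger-Courtois,Rudd2} is defined with closed
curves and their stable areas. It agrees with $h_1$ up to a factor depending
on $n$. One inequality follows from \cite[Section 5]{Federer}, and the other
is contained in the proof of the main estimate for that constant in
\cite{Rudd2}. We do not use this comparison in the proofs.
\end{remark}

\begin{remark}
For simplicial complexes, the analogs of Theorem \ref{thmCB} are known to fail
when the isoperimetric constant is defined with $\Z_2$-coefficients
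\cite{Gundert-Wagner,SKM}. Here both sides are defined over $\R$, and only the
norm changes. Sequences of $3$-manifolds with $\lambda_1$, respectively $h_1$,
bounded below were constructed in \cite{AAGLZ}, respectively \cite{Zung}.
\end{remark}

\begin{remark}
Our covers have Betti numbers proportional to their volumes. We make no claim
about rational homology spheres, about covers whose injectivity radii tend to
infinity, or about fillings with integer coefficients.
\end{remark}

The proofs rest on the fact that (\ref{defP}) involves only the differential
$d$ and the norms. It is therefore stable under bounded chain homotopy
equivalences, and can be computed on a cover from a matrix. We find one
manifold whose covers produce all sufficiently sparse integer matrices. The
matrices that we then use come from a weighted divergence operator on a tree.
This operator can be inverted by summing toward the root or by spreading
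toward the leaves. The first method is efficient when $q$ is small and the
second when $q$ is large. The weights are chosen so that neither is efficient
on a prescribed interval of exponents. The dependence on $q$ of the direction
in which one should integrate is familiar from Pansu's work on the
$L^q$-cohomology of negatively curved spaces \cite{Pansu}.

Section \ref{sec2} reduces Poincar\'e constants to matrices and derives the
constraints (\ref{adm}). The manifold $M$ is built in Section \ref{sec3} and
the matrices in Section \ref{sec4}. Section \ref{sec5} puts these together.
Throughout, $q'$ is the exponent conjugate to $q$ and $t_+ = \max(t,0)$.

\section{Poincar\'e constants of finite covers} \label{sec2}

In this section we express $P_{p,q}$ of a cover, up to a uniform factor, in
terms of a finite matrix. Subsection \ref{sub21} collects some linear algebra
and Subsection \ref{sub22} has the comparison. The necessary conditions are
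derived in Subsection \ref{sub23}.

\subsection{Norms of preimages} \label{sub21}

For a linear map $B$ between normed spaces, not necessarily bounded, put
\begin{equation}
\kappa(B) = \sup_{y \in \Image(B),\, y \neq 0}
\frac{\inf\{\|f\| : Bf = y\}}{\|y\|},
\end{equation}
with $\kappa(0) = 0$. We write $\kappa_q$ when both norms are $\ell^q$-norms
or $L^q$-norms. Thus $P_{p,q}$ is $\kappa_q$ of
$d : \Omega^p \to \Omega^{p+1}$.

\begin{lemma} \label{lemlin}
For real matrices, the following hold.
\begin{enumerate}
\item $\kappa_q(B^T) = \kappa_{q'}(B)$.
\item $\kappa_q(\bigoplus_i B_i) = \max_i \kappa_q(B_i)$.
\item If $B$ has at most $m$ rows and at most $m$ columns then
$\kappa_q(B) \le m^{|1/q - 1/r|} \kappa_r(B)$.
\end{enumerate}
\end{lemma}
\begin{proof}
The annihilator of $\Ker(B)$ is $\Image(B^T)$. Hence for $B \neq 0$,
\[
\kappa_q(B) = \sup \frac{\langle Bf, g\rangle}{\|Bf\|_q \, \|B^T g\|_{q'}},
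\]
the supremum being over $f$ and $g$ with nonzero denominator. This gives (1).
Part (2) is clear. Part (3) follows from the inequalities
$\|\cdot\|_r \le \|\cdot\|_q \le m^{1/q-1/r}\|\cdot\|_r$, valid on $\R^m$ for
$q \le r$. One of them is applied to $y$ and the other to its preimage.
\end{proof}

Say that two cochain complexes of normed spaces are \emph{$R$-equivalent} if
there are cochain maps in both directions, and homotopies from the two
compositions to the identities, all of norm at most $R$. The next lemma is a
variant of the homotopy invariance argument of Gromov and Shubin
\cite{Gromov-Shubin}.

\begin{lemma} \label{lemhom}
If $({\mathcal A}, d_{\mathcal A})$ and $({\mathcal B}, d_{\mathcal B})$ are
$R$-equivalent then in each degree,
$\kappa(d_{\mathcal A}) \le R^2 \kappa(d_{\mathcal B}) + R$.
\end{lemma}
\begin{proof}
Let $\Phi : {\mathcal A} \to {\mathcal B}$ and
$\Psi : {\mathcal B} \to {\mathcal A}$ be the cochain maps, with
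$1 - \Psi\Phi = d\Theta + \Theta d$. If $y$ is exact then so is $\Phi y$. For
any $b$ with $db = \Phi y$, we have $d(\Psi b + \Theta y) = y$. Now take the
infimum over $b$.
\end{proof}

\subsection{Comparison with matrices} \label{sub22}

Let $\theta : \pi_1(M) \to G$ be a homomorphism. A finite $G$-set $X$
determines a cover $M_X \to M$ of degree $|X|$, to which we lift the metric.
Let $C_*$ be a finite complex of finitely generated free $\Z G$-modules, with
chosen bases, that is chain homotopy equivalent to $C_*(M;\Z G)$. The terms of
$\Hom_G(C_*, \R^X)$ are sums of copies of $\R^X$, and so carry
$\ell^q$-norms. Let $\delta^p_X$ be its differential on the term of degree
$p$.

Comparisons like the following one are well known; see
\cite{GKS,Mantuano} and \cite[Section 3]{Zung}. We give a proof because we
need uniformity in $q$, with the endpoints included.

\begin{proposition} \label{propcomp}
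There is a constant $C$, independent of $X$ and of $q \in [1,\infty]$, such
that for $0 \le p \le n-1$,
\[
C^{-1}\big(1 + \kappa_q(\delta_X^p)\big) \le P_{p,q}(M_X) \le
C\big(1 + \kappa_q(\delta_X^p)\big).
\]
\end{proposition}
\begin{proof}
In this proof, ``bounded'' means bounded independently of $X$ and $q$.

First, $P_{p,q}(M_X)$ is bounded below. To see this, fix forms $\alpha$ and
$\gamma$, of degrees $p$ and $n-p-1$ and supported in a small ball of $M$,
with $\int \alpha \wedge d\gamma \neq 0$. Lift them to one sheet. For closed
$\beta$ we have
$\|\alpha+\beta\|_q \|d\gamma\|_{q'} \ge |\int \alpha \wedge d\gamma|$, which
gives the bound. By Lemma \ref{lemhom}, it now suffices to show that
$\Omega^*(M_X)$ and $\Hom_G(C_*,\R^X)$ are $R$-equivalent with $R$ bounded.

Cover $M$ by finitely many balls whose radius is less than one tenth of the
convexity radius. The nerve ${\mathcal N}$ of this covering is homotopy
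equivalent to $M$. Lift the balls, along with a subordinate smooth partition
of unity, to obtain balls $U_i \subset M_X$ and functions $\chi_i$. The nerve
of $\{U_i\}$ is the corresponding cover ${\mathcal N}_X$ of ${\mathcal N}$.
A matrix over $\Z G$ acts on copies of $\R^X$ by a fixed linear combination of
permutations, so it acts boundedly. Hence a chain homotopy equivalence between
$C_*$ and $C_*({\mathcal N};\Z G)$ gives a bounded equivalence between
$\Hom_G(C_*,\R^X)$ and the simplicial cochain complex $C^*({\mathcal N}_X)$.

Consider the \v{C}ech--de Rham double complex \cite[Section 8]{Bott-Tu}. Its
term of bidegree $(k,l)$ is the sum, over the $k$-simplices $\sigma$ of
${\mathcal N}_X$, of the $l$-forms on the intersection $U_\sigma$ that extend
smoothly to $M_X$. We use the $\ell^q$-sum of the $L^q$-norms. Choose signs so
that $d$ anticommutes with the \v{C}ech differential $\delta$, and put
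$D = d+\delta$. The operator $\delta$ is bounded. Both $\Omega^*(M_X)$ and
$C^*({\mathcal N}_X)$ map boundedly to the total complex. We will give bounded
contractions of the two mapping cones. The components of such a contraction
are a homotopy inverse and the two homotopies, so this will finish the proof.

The first cone is obtained by adjoining $\Omega^*(M_X)$ in degree $k=-1$. The
bounded operator $(S\omega)_\sigma = \sum_i \chi_i \omega_{i\sigma}$ satisfies
$\delta S + S\delta = 1$. The operator $dS + Sd$ is given, up to sign, by
$\sum_i d\chi_i \wedge \omega_{i\sigma}$. It is bounded and raises $l$, so its
$(n+2)$-nd power vanishes. Therefore $DS+SD = 1 + (dS+Sd)$ has a bounded
inverse, which commutes with $D$. Then $S(DS+SD)^{-1}$ is a bounded
contraction.

The second cone is obtained by adjoining $C^*({\mathcal N}_X)$ in degree
$l=-1$. On each convex set $U = U_\sigma$ we use the averaged homotopy
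operator of Iwaniec and Lutoborski \cite{Iwaniec-Lutoborski}, as follows. Let
$\mu$ be a smooth probability measure with compact support in $U$, lifted from
a fixed choice on $M$. For $y,z \in U$ and $s \in [0,1]$, put
$c_y(s,z) = \exp_z((1-s)\exp_z^{-1}y)$. Define
\[
K\omega = \int_U \int_0^1 \iota_{\partial_s} c_y^*\omega \; ds \, d\mu(y)
\]
on forms of positive degree, and $Kf = \int f \, d\mu$ on functions. These
formulas preserve smoothness up to the boundary, and $dK + Kd = 1$ on the
augmented complex. The derivatives of $c_y$ are bounded. For fixed $s$ and
$z$, the image of $\mu$ under $y \mapsto c_y(s,z)$ is supported within
distance $C(1-s)$ of $z$ and has density at most $C(1-s)^{-n}$. Integrating
over $s$ gives
\[
|K\omega|(z) \le C \int_U \dist(z,z')^{1-n} \, |\omega|(z') \, dz'.
\]
By Schur's test, $K$ is bounded. Give $K$ the same signs as $d$. Then
$DK + KD = 1 + (\delta K + K\delta)$, where $\delta K + K\delta$ is bounded
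and lowers $l$. As before, $K(DK+KD)^{-1}$ is a bounded contraction.
\end{proof}

\begin{lemma} \label{lemh}
$h_p(M) = P_{p,\infty}(M)^{-1}$.
\end{lemma}
\begin{proof}
Let ${\mathcal Z}$ be the space of $p$-currents of finite mass that vanish on
closed forms. For $Z \in {\mathcal Z}$ put
$\Fill(Z) = \sup\{Z(\alpha) : \|d\alpha\|_\infty \le 1\}$. By the Hahn--Banach
theorem, $\Fill(Z)$ is the least mass of a current with boundary $Z$. By the
same theorem, the distance in $L^\infty$ from $\alpha$ to the closed forms is
the supremum of $Z(\alpha)$ over the unit ball of ${\mathcal Z}$. Hence
$P_{p,\infty} = \sup_Z \Fill(Z)/\mass(Z)$. This is finite by Proposition
\ref{propcomp}, so ${\mathcal Z}$ consists exactly of the boundaries of normal
currents. The lemma follows.
\end{proof}

\subsection{Necessary conditions} \label{sub23}

\begin{proposition} \label{propnec}
For any closed connected oriented $M$ there is a constant $C$ such that every
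finite cover $M'$ satisfies $P_{p,q}(M') \ge C^{-1}$,
\[
P_{p,q}(M') \le C \vol(M')^{|1/q - 1/r|} P_{p,r}(M')
\quad \mbox{and} \quad
P_{p,q}(M') \le C P_{n-1-p,q'}(M').
\]
\end{proposition}
\begin{proof}
Apply Proposition \ref{propcomp} with $G = \pi_1(M)$ and with the chain
complex of a triangulation. This gives the first inequality. The matrices have
size at most $C\vol(M')$, so Lemma \ref{lemlin}(3) gives the second. For the
dual cell decomposition, the coboundary in degree $n-1-p$ is, up to sign, the
transpose of the coboundary of the triangulation in degree $p$. So Proposition
\ref{propcomp} and Lemma \ref{lemlin}(1) give the third.
\end{proof}

Taking logarithms shows that (2) implies (1) in Theorem \ref{thmmain}.

\section{A manifold whose covers realize sparse matrices} \label{sec3}

In this section we construct $M$ and prove the following property of it. Call
a square integer matrix \emph{sparse} if each row and each column has
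$\ell^1$-norm at most $60$.

\begin{proposition} \label{propuniv}
For each $n \ge 3$ there are a closed connected oriented Riemannian
$n$-manifold $M$, hyperbolic if $n=3$, and a constant $C$ such that the
following holds. Let $Y$ be a nonempty finite set. For
$1 \le p \le \frac{n-1}{2}$, let $B_p$ be a sparse matrix indexed by $Y$. Then
there is a connected cover $M' \to M$ of degree $2|Y|$, with
$h(M') \ge C^{-1}$, such that for $1 \le p \le n-2$ and all $q$, the number
$P_{p,q}(M')$ is within a factor $C$ of
\[
\begin{cases}
1 + \kappa_q(B_p) & \mbox{if } 2p < n-1, \\
1 + \kappa_q(B_p) + \kappa_{q'}(B_p) & \mbox{if } 2p = n-1, \\
1 + \kappa_{q'}(B_{n-1-p}) & \mbox{if } 2p > n-1.
\end{cases}
\]
\end{proposition}

Subsection \ref{sub31} has the construction of $M$ and Subsection \ref{sub32}
that of the cover.

\subsection{The base manifold} \label{sub31}

We use the existence of expanders in the following form: there are
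$r \in \Z^+$ and $\eta > 0$ such that every finite set has $r$ permutations
whose Schreier graph has edge expansion at least $\eta$. Random permutations
will do for large sets \cite{HLW}, and a cyclic permutation for the others.

Start with the boundary connected sum of the $(n+1)$-manifolds
\[
S^{p+1} \times D^{n-p} \quad \mbox{and} \quad S^{n-p} \times D^{p+1},
\qquad 1 \le p \le \tfrac{n-1}{2}.
\]
Let $u_p$ and $v_p$ be the two core spheres for a given $p$. For each $p$,
plumb these two summands together at $120$ points, compatibly with the
orientation, so that $u_p$ meets $v_p$ positively at $60$ points and
negatively at $60$ points. Attach $r$ further oriented $1$-handles. Call the
result $W$, and put $M_0 = \partial W$.

The manifold $W$ is homotopy equivalent to a wedge of circles and of the
spheres $u_p$ and $v_p$, whose dimensions lie between $2$ and $n-1$. Its
fundamental group $F$ is free. There are generators $g_{p,j}$ and $g'_{p,j}$,
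$1 \le j \le 60$, for the positive and negative plumbing points, and
generators $e_1, \ldots, e_r$ for the $1$-handles. The $\Z F$-valued
intersection number of $u_p$ and $v_p$ is
\begin{equation}
\Lambda_p = \sum_{j=1}^{60} (g_{p,j} - g'_{p,j}).
\end{equation}
The spheres are embedded with trivial normal bundles, and those for different
$p$ are disjoint. Hence all other intersection numbers between them vanish.

\begin{lemma} \label{lemcone}
The complex $C_*(M_0;\Z F)$ is chain homotopy equivalent to the direct sum of
\begin{enumerate}
\item the chain complex $Q$ of the Cayley graph of $F$, in degrees $1$ and $0$,
\item the dual of $Q$, in degrees $n$ and $n-1$, and
\item for each $p \le \frac{n-1}{2}$, two complexes $\Z F \to \Z F$, in degrees
$(p+1,p)$ and $(n-p,n-p-1)$. Up to signs, one of these maps is multiplication
by $\Lambda_p$ and the other is multiplication by its conjugate.
\end{enumerate}
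\end{lemma}
\begin{proof}
The complex $C_*(W;\Z F)$ is equivalent to the sum of $Q$ and the free modules
on the $u_p$ and $v_p$, the latter with zero differential. By
Poincar\'e--Lefschetz duality, $C_*(W,M_0;\Z F)$ is equivalent to the sum of
the dual of $Q$, in degrees $n+1$ and $n$, and the free modules on dual
generators $u_p^*$ and $v_p^*$, in degrees $n-p$ and $p+1$.

Consider the map $C_*(W) \to C_*(W,M_0)$ in these models. It can only be
nonzero in degrees $2$ through $n-1$. In those degrees both models coincide
with their homology. So the map is the one induced on homology, which is the
adjoint of the intersection form. It sends $u_p$ to a multiple of $v_p^*$ and
$v_p$ to a multiple of $u_p^*$, with coefficients as stated. Finally,
$C_*(M_0)$ is equivalent to the shifted mapping cone of this map, whose term
of degree $k$ is $C_k(W) \oplus C_{k+1}(W,M_0)$.
\end{proof}

If $n \ge 4$, put $M = M_0$, with any Riemannian metric.

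If $n=3$, we use the main theorem of Auckly, Kim, Melvin and Ruberman
\cite{AKMR}, for the trivial group action. It gives an oriented cobordism $V$
from $M_0$ to a closed hyperbolic $3$-manifold $M$, and a homomorphism
$\pi_1(V) \to \pi_1(M_0)$ extending the identity of $\pi_1(M_0)$, such that
both inclusions into $V$ induce isomorphisms on homology with coefficients in
$\Z\pi_1(M_0)$. A homology isomorphism between finite complexes of free
modules is a chain homotopy equivalence. Composing with $\pi_1(M_0) \to F$, we
obtain a homomorphism $\pi_1(M) \to F$ for which $C_*(M;\Z F)$ is chain
homotopy equivalent to $C_*(M_0;\Z F)$.

In either case, we apply Proposition \ref{propcomp} with $G=F$ and with the
complex of Lemma \ref{lemcone}. Let $X$ be a finite $F$-set. Then $\delta_X^0$
is the coboundary of the Schreier graph of $X$, and $\delta_X^{n-1}$ is its
transpose. After replacing the generators by their inverses if the conventions
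require it, the summands in Lemma \ref{lemcone}(3) contribute the operator
$\Lambda_p$ on $\R^X$ to $\delta_X^p$, and its transpose to
$\delta_X^{n-1-p}$. These identifications are up to signs and zero summands,
which do not affect $\kappa_q$.

\subsection{The covers} \label{sub32}

\begin{proof}[Proof of Proposition \ref{propuniv}]
Put $X = Y \times \{\pm 1\}$. As in the theory of $2$-lifts of graphs
\cite{Bilu-Linial}, split $\R^X$ into even and odd functions. Each signed
permutation matrix indexed by $Y$ comes from a permutation of $X$, which acts
on the odd functions by that matrix and on the even functions by the
underlying unsigned matrix.

Fix $p$. Regard $B_p$ as a bipartite multigraph with signed edges. Its degrees
are at most $60$, so by K\"onig's edge coloring theorem it is a union of $60$
matchings. That is, $B_p = \sum_{j=1}^{60} B_{p,j}$, where $B_{p,j}$ has
entries in $\{0,\pm1\}$, with at most one nonzero entry in each row and
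column. Choose a matrix $J_{p,j}$ with entries in $\{0,1\}$ that completes the
support of $B_{p,j}$ to that of a permutation matrix. Then
$J_{p,j} + B_{p,j}$ and $J_{p,j} - B_{p,j}$ are signed permutation matrices
with the same underlying permutation. Let $g_{p,j}$ and $g'_{p,j}$ act on $X$
by the corresponding permutations.

With this choice, $\Lambda_p$ vanishes on the even functions and acts by
$2B_p$ on the odd functions. Taking the odd part does not increase
$\ell^q$-norms. Hence $\kappa_q(\Lambda_p) = \frac12 \kappa_q(B_p)$.

Let $e_1, \ldots, e_r$ act on $X$ with edge expansion at least $\eta$, and put
$M' = M_X$. The Schreier graph is connected, so $\HH^0(M';\R) = \R$ and $M'$
is connected. Applying the expansion to the level sets of a function with
median zero gives $\kappa_1(\delta_X^0) \le \eta^{-1}$. Equivalently,
$\kappa_\infty(\delta_X^{n-1}) \le \eta^{-1}$. By Proposition \ref{propcomp}
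and Lemma \ref{lemh}, $h(M') = h_{n-1}(M')$ is bounded below. The other
assertions follow from Proposition \ref{propcomp} and Lemma \ref{lemlin}.
\end{proof}

\section{Weighted trees} \label{sec4}

In this section we construct sparse matrices for which $\log \kappa_q$, as a
function of $x = 1/q$, is essentially a tent. Subsection \ref{sub41} treats a
divergence operator, and Subsection \ref{sub42} combines two such operators.

Fix $L, N \in \Z^+$ and put $H = 2NL$. Let ${\mathcal T}$ be the rooted tree
with levels $0, \ldots, H$ in which level $k$ has
$n_k = 2^{\lfloor k/L \rfloor}$ vertices, and each vertex of level $k<H$ has
$n_{k+1}/n_k \in \{1,2\}$ children. Then
\begin{equation} \label{size}
4^N \le |{\mathcal T}| \le 2L \cdot 4^N.
\end{equation}

\begin{proposition} \label{proptent}
For $a \in [0,1]$ and $t \in [0,L-1]$ there is a sparse matrix $B_{a,t}$,
indexed by ${\mathcal T}$, such that for all $q \in [1,\infty]$, putting
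$\tau = t - |1/q - a|$, we have
\begin{equation} \label{tent1}
2^{-8} \, 4^{N\tau} \le \kappa_q(B_{a,t}) \le 4(H+1)^2 \, 4^{N\tau_+}.
\end{equation}
If $\tau < 0$ then in addition
\begin{equation} \label{tent2}
\kappa_q(B_{a,t}) \le 16 L^2 \tau^{-2}.
\end{equation}
\end{proposition}

\subsection{The divergence operator} \label{sub41}

Let $\ell : [0,2N] \to \R$ be the continuous function with $\ell(0) = 0$ that
has slope $1-a-t$ on $[0,N]$ and slope $1-a+t$ on $[N,2N]$. Put
$w_k = 2^{\lfloor \ell(k/L) \rfloor}$. The slopes are at most $L$ in absolute
value, so $w_k/w_{k+1} \in \{\frac12, 1, 2\}$.

Let ${\mathcal T}^\circ$ be the set of vertices of level less than $H$, and
write $|v|$ for the level of $v$. Define
$A = A_{a,t} : \R^{\mathcal T} \to \R^{{\mathcal T}^\circ}$ by
\begin{equation} \label{defA}
(Af)(v) = f(v) - \frac{w_{|v|}}{w_{|v|+1}}
\sum_{u \text{ a child of } v} f(u).
\end{equation}
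The matrix $2A$ has integer entries. Its rows have $\ell^1$-norm at most $10$,
and its columns at most $6$.

Put $x = 1/q$ and
\begin{equation}
\rho_k = w_k \, n_k^{x-1}, \qquad \psi(s) = \ell(s) + (x-1)s.
\end{equation}
The function $\psi$ has slope $x-a-t$ on $[0,N]$ and slope $x-a+t$ on
$[N,2N]$. The numbers $\rho_k$ and $2^{\psi(k/L)}$ agree within a factor of
two, so
\begin{equation} \label{ratio}
\rho_j/\rho_k \le 4 \cdot 2^{\psi(j/L) - \psi(k/L)}.
\end{equation}

\begin{lemma} \label{lemA}
The operator $A$ is surjective and $\kappa_q(A) \le 4(H+1) 2^{N\tau_+}$. If
$\tau<0$ then $\kappa_q(A) \le 8L/|\tau|$.
\end{lemma}
\begin{proof}
Write $v \preceq u$ if $v$ lies on the path from the root to $u$, and
$v \prec u$ if also $v \neq u$. For $y \in \R^{{\mathcal T}^\circ}$ and
$v \in {\mathcal T}$, put
\[
(R_{\uparrow} y)(v) = \sum_{u \in {\mathcal T}^\circ,\, v \preceq u}
\frac{w_{|v|}}{w_{|u|}} \, y(u), \qquad
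(R_{\downarrow} y)(v) = - \sum_{u \prec v}
\frac{w_{|v|}}{w_{|u|}} \, \frac{n_{|u|}}{n_{|v|}} \, y(u).
\]
Substitution in (\ref{defA}) gives $AR_\uparrow = AR_\downarrow = 1$.

Summing over disjoint groups of $m$ coordinates has $\ell^q$-norm $m^{1-x}$.
Repeating each coordinate $m$ times has $\ell^q$-norm $m^x$. Hence the block
of $R_\uparrow$ from level $k$ to level $j \le k$ has norm
$(w_j/w_k)(n_k/n_j)^{1-x} = \rho_j/\rho_k$. The block of $R_\downarrow$ from
level $k$ to level $j>k$ has norm
$(w_j/w_k)(n_k/n_j)(n_j/n_k)^x = \rho_j/\rho_k$. For a fixed value of $|j-k|$,
the blocks have disjoint sources and disjoint targets. Therefore
\begin{equation} \label{blocks}
\|R_\uparrow\| \le \sum_{i=0}^H \max_k \frac{\rho_{k-i}}{\rho_k}, \qquad
\|R_\downarrow\| \le \sum_{i=1}^H \max_k \frac{\rho_{k+i}}{\rho_k}.
\end{equation}

If $x \ge a$, we use $R_\uparrow$. The slope of $\psi$ is $-\tau$ on $[0,N]$
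and is at least $\max(0,-\tau)$ on $[N,2N]$. So for $s' \le s$, the difference
$\psi(s') - \psi(s)$ is at most $N\tau_+$, and it is at most $-|\tau||s-s'|$
when $\tau<0$.

If $x \le a$, we use $R_\downarrow$. The slope of $\psi$ is at most
$\min(0,\tau)$ on $[0,N]$ and is $\tau$ on $[N,2N]$. So the same two bounds
hold for $s' \ge s$.

In both cases, (\ref{ratio}) and (\ref{blocks}) give the first estimate. If
$\tau<0$ then $|\tau| \le 1$, and they give
$\kappa_q(A) \le 4\sum_{i \ge 0} 2^{-i|\tau|/L} \le 8L/|\tau|$.
\end{proof}

\subsection{The tent} \label{sub42}

\begin{proof}[Proof of Proposition \ref{proptent}]
Let $\widehat{A} = A_{1-a,t}$, with weights $\widehat{w}_k$. We consider
$\widehat{A}$ at the exponent $q'$. Its value of $\tau$ is then the same as
that of $A$ at the exponent $q$, and its numbers $\rho_k$ are
$\widehat{\rho}_k = \widehat{w}_k n_k^{-x}$. Put
\begin{equation}
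B = B_{a,t} = 4\widehat{A}^T A.
\end{equation}
This is an integer matrix whose rows and columns have $\ell^1$-norm at most
$6 \cdot 10$, so it is sparse.

The operator $A$ is surjective and $\widehat{A}^T$ is injective. Thus $Bf = b$
can be solved by first finding the unique $y$ with $\widehat{A}^T y = b$, and
then solving $4Af = y$. By Lemma \ref{lemlin}(1),
\[
\kappa_q(B) \le \tfrac14 \, \kappa_q(A) \, \kappa_{q'}(\widehat{A}).
\]
Lemma \ref{lemA} now gives (\ref{tent2}) and the upper bound in (\ref{tent1}).

For the lower bound, take $y(v) = 1/\widehat{w}_{|v|}$ on
${\mathcal T}^\circ$ and put $b = \widehat{A}^T y$. Then $b$ lies in
$\Image(B)$. It equals $1/\widehat{w}_0$ at the root, $-1/\widehat{w}_H$ on
level $H$, and zero elsewhere. Hence
\begin{equation} \label{bnorm}
\|b\|_q \le \widehat{\rho}_0^{\,-1} + \widehat{\rho}_H^{\,-1}.
\end{equation}
Suppose that $Bf = b$, so that $4Af = y$. Put
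$\sigma_k = w_k^{-1} \sum_{|v|=k} f(v)$. Summing (\ref{defA}) over level $k$
gives
\[
\sigma_k - \sigma_{k+1} = \frac{n_k}{4 w_k \widehat{w}_k}
= \frac{1}{4\rho_k \widehat{\rho}_k}.
\]
All of these differences are positive. By H\"older's inequality,
$|\sigma_k| \le \|f\|_q/\rho_k$. With $m = H/2 = NL$, we obtain
\begin{equation} \label{fnorm}
\|f\|_q \big(\rho_0^{-1} + \rho_H^{-1}\big) \ge \sigma_0 - \sigma_H \ge
\frac{1}{4\rho_m \widehat{\rho}_m}.
\end{equation}
The slope of $\psi$ is at most $-\tau$ on $[0,N]$ and at least $\tau$ on
$[N,2N]$. By (\ref{ratio}), both $\rho_m/\rho_0$ and $\rho_m/\rho_H$ are at
most $4 \cdot 2^{-N\tau}$. The same holds for $\widehat{\rho}$. Now
(\ref{bnorm}) and (\ref{fnorm}) give
\[
\frac{\|f\|_q}{\|b\|_q} \ge \frac{1}{4\,(8 \cdot 2^{-N\tau})^2}
= 2^{-8} \, 4^{N\tau}. \qedhere
\]
\end{proof}

\section{Prescribing the Poincar\'e constants} \label{sec5}

In this section we prove the results stated in the introduction. They all
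follow from the next estimate, in which $M$ is the manifold of Proposition
\ref{propuniv}.

\begin{proposition} \label{propquant}
For each $L \in \Z^+$ there is a constant $C = C(M,L)$ such that the following
holds. Let $(\phi_1,\ldots,\phi_{n-2})$ be admissible, with all
$\phi_p \le L-1$. Then for each $N \in \Z^+$ there is a connected cover $M_N$
with
\[
C^{-1} N 4^N \le \vol(M_N) \le C N 4^N, \qquad h(M_N) \ge C^{-1},
\]
and, for $1 \le p \le n-2$ and $x = 1/q \in [0,1]$,
\begin{equation} \label{quant1}
C^{-1} 4^{N\phi_p(x)} \le P_{p,q}(M_N) \le C N^2 \, 4^{N\phi_p(x)}.
\end{equation}
If $0 < \xi \le 1$ and $x$ has distance at least $\xi$ from $\supp(\phi_p)$
then
\begin{equation} \label{quant2}
P_{p,q}(M_N) \le C \xi^{-2}.
\end{equation}
\end{proposition}
\begin{proof}
Put $Y = \{0,\ldots,N\} \times {\mathcal T}$ and $a_i = i/N$. For
$p \le \frac{n-1}{2}$, let $B_p$ be the block diagonal matrix whose $i$-th
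block is $B_{a_i, \phi_p(a_i)}$ if $\phi_p(a_i)>0$, and is zero otherwise.
This matrix is sparse. Let $M_N$ be the cover given by Proposition
\ref{propuniv}. The bound on $h$ is part of that proposition, and the volume
bounds follow from (\ref{size}).

We first prove (\ref{quant1}) and (\ref{quant2}) with $1 + \kappa_q(B_p)$ in
place of $P_{p,q}(M_N)$. By Lemma \ref{lemlin}(2), it suffices to apply
Proposition \ref{proptent} to the blocks. Put
$\tau_i = \phi_p(a_i) - |x-a_i|$.

As $\phi_p$ is $1$-Lipschitz and nonnegative, $(\tau_i)_+ \le \phi_p(x)$ for
all $i$. This gives the upper bound in (\ref{quant1}).

If $a_i$ is a grid point nearest to $x$ then
$\tau_i \ge \phi_p(x) - \frac1N$. This gives the lower bound when the $i$-th
block is nonzero. If that block is zero then $\phi_p(x) \le \frac{1}{2N}$, and
the lower bound is trivial.

Suppose now that $x$ has distance at least $\xi$ from $\supp(\phi_p)$, and
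that $\phi_p(a_i)>0$. The function $\phi_p$ is positive at all points of
$[0,1]$ whose distance from $a_i$ is less than $\phi_p(a_i)$. Hence the
segment from $a_i$ to $x$ contains a point of $\supp(\phi_p)$ at distance
$\phi_p(a_i)$ from $a_i$. It follows that $\tau_i \le -\xi$, and (\ref{tent2})
gives (\ref{quant2}).

Replacing $q$ by $q'$ replaces $x$ by $1-x$. So $1 + \kappa_{q'}(B_p)$
satisfies the same estimates with the function $\phi_p(1-x) =
\phi_{n-1-p}(x)$. The three cases in Proposition \ref{propuniv} now give the
result in every degree.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmmain}]
We showed in Subsection \ref{sub23} that (2) implies (1). Given an admissible
tuple, choose $L \ge 1 + \max_{p,x} \phi_p(x)$ and take the covers of
Proposition \ref{propquant}. Since $\log\vol(M_N) = N\log 4 + O(\log N)$,
condition (2) follows from (\ref{quant1}). The remaining assertions are the
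bound on $h(M_N)$ and (\ref{quant2}).
\end{proof}

\begin{proof}[Proof of Corollary \ref{corCB}]
For (1), apply Theorem \ref{thmmain} with
\[
\phi_p(x) = \left(\tfrac12 - \tfrac{\epsilon}{4} - |x - \tfrac12|\right)_+
\]
for all $p$. The support does not contain $0$. By (\ref{ends}), $h_p(M_N)$ is
bounded below for $1 \le p \le n-2$, and so is $h_{n-1}(M_N) = h(M_N)$. On the
other hand, $\lambda_p(M_N) = \vol(M_N)^{-1 + \epsilon/2 + o(1)}$ for
$1 \le p \le n-2$.

For (2), take $\phi_p(x) = (|x-\frac12| - \frac{\epsilon}{2})_+$ for all $p$.
The support does not contain $\frac12$, so $\lambda_p(M_N)$ is bounded below
for $1 \le p \le n-2$. The degrees $0$ and $n-1$ are covered by Cheeger's
inequality. On the other hand,
$h_p(M_N) = \vol(M_N)^{-1/2 + \epsilon/2 + o(1)}$ for $1 \le p \le n-2$.

In both cases, we discard finitely many $N$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmclosed}]
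For $j \in \Z^+$, put $\phi_p(x) = (j^{-1} - \dist(x,E_p))_+$, with
$\phi_p = 0$ if $E_p$ is empty. This tuple is admissible. Let $M_j$ be the
cover given by Proposition \ref{propquant} with $L=2$ and $N=j^2$. The
constant $C$ does not depend on $j$.

If $1/q \in E_p$ then (\ref{quant1}) gives $P_{p,q}(M_j) \ge C^{-1}4^j$. If
$1/q \notin E_p$, put $\xi = \frac12\min(1,\dist(1/q,E_p))$. For
$j \ge \xi^{-1}$, the distance from $1/q$ to $\supp(\phi_p)$ is at least
$\xi$, and (\ref{quant2}) gives $P_{p,q}(M_j) \le C\xi^{-2}$.
\end{proof}

\end{document}
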